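# The type problem for arbitrary Fenchel–Nielsen parameters, and the Brjuno condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition on the Fenchel–Nielsen parameters of a hyperbolic surface for it to be parabolic, that is, to have ergodic geodesic flow. Nothing is assumed about the topology, the lengths or the twists. The parameters define an interval exchange on the cuffs, and an explicit electrical network with at most two vertices per pair of pants. The surface is complete if and only if a certain series diverges along every orbit of the exchange. It is parabolic if and only if, in addition, the network is recurrent.

For tight flutes with constant twist $t$ the answer is arithmetic. If $t=p/q$ and the lengths $\ell_n$ are concave, the flute is parabolic exactly when $\sum e^{-\ell_n/2q}=\infty$. Hence increasing the twists can destroy parabolicity. If $\ell_n=\sqrt n\log n$, the flute is parabolic exactly when $t$ is irrational and not a Brjuno number.

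## 1. Introduction and results

### 1.1. The type problem

A Riemann surface is *parabolic* if it has no Green's function. For a complete hyperbolic surface this is equivalent to recurrence of Brownian motion and to ergodicity of the geodesic flow [AS, Su]. Basmajian, Hakobyan and Šarić [BHS] proposed to decide parabolicity from the lengths and twists of a pants decomposition. They found sufficient conditions, and proved them necessary for zero-twist flutes and for half-twist flutes with concave lengths.

Later characterizations concern two situations.

- When the cuff lengths are bounded above, Bordenave, Dong and Šarić [BDS] proved that parabolicity is equivalent to recurrence of the dual graph weighted by the lengths. Here the twists play no role.
- For flutes with twists in $\{0,1/2\}$, and for related symmetric surfaces, Pandazis and Šarić [PS] proved that parabolicity is equivalent to completeness.

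Completeness of flutes with arbitrary twists was characterized in [GL]. Hakobyan, Pandazis and Šarić [HPS, §1.3] list necessary and sufficient conditions for parabolicity of flutes as a main problem. They also ask for explicit parameters giving a complete flute that is not parabolic.

We characterize both completeness and parabolicity for all topological types and all parameters. We then evaluate the criterion for flutes with constant twist.

### 1.2. General results

Let $X$ be a connected surface glued from infinitely many geodesic pairs of pants, with every boundary geodesic, or *cuff*, glued to another. Punctures count as boundary components of length zero. Every infinite type hyperbolic surface without funnels is such an $X$, possibly with half-planes attached. Half-planes occur exactly when $X$ is incomplete, and then neither surface is parabolic [AR, BS], [BHS, §2]. Surfaces with funnels are never parabolic.

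Let $P$ be a pair of pants with boundary lengths $a_1\ge a_2\ge a_3\ge0$. Its *spine* is the following metric graph.

- If $a_1<a_2+a_3$, it is the theta graph with edge lengths $(a_i+a_j-a_k)/2$.
- Otherwise it consists of loops of lengths $a_2$ and $a_3$, joined by a bar of length $(a_1-a_2-a_3)/2$. Edges of length zero are collapsed.

The boundary $\partial P$ runs at unit speed along both sides of every edge. In the first case the seams of $P$ have their feet over the midpoints of the edges. In the second, the two seams from the longest cuff have their feet over the midpoints of the loops. Points of $\partial P$ over vertices are called *corners*.

Let $\Sigma$ be the disjoint union of all the $\partial P$, with length measure $dx$. Each cuff appears twice in $\Sigma$. The involution $\iota$ that exchanges the two copies records the twists. The involution $\sigma$ that exchanges the two sides of each edge records the lengths. Thus
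$$T=\iota\circ\sigma$$
is an interval exchange, defined off the corners and read directly from the Fenchel–Nielsen parameters. For $x\in\Sigma$, let $v(x)$ be the vertex nearest to the image of $x$ in its spine, and put
$$w(x)=e^{-\operatorname{dist}(x,\,v(x))}.$$

**Theorem 1.1 (Completeness).** *$X$ is complete if and only if $\sum_{k\ge0}w(T^kx)=\infty$ for every $x$ whose forward orbit is defined. It suffices to check this for almost every $x$.*

Let $V$ be the set of vertices of all the spines. If the spine of $P$ has two vertices, at distance $m$, join them by a conductance $\kappa_P=1/(e^{m/2}-1)$. In addition, join any distinct $v,v'\in V$ by the conductance
$$\sum_{j\ge1}\int_{\{v(x)=v,\ v(T^jx)=v'\}}w(x)\,p_j(x)\,dx,\qquad p_j(x)=w(T^jx)\prod_{0<k<j}\bigl(1-w(T^kx)\bigr).\tag{1.1}$$
In words, a particle is emitted with density $w$, follows $T$, and is absorbed at each step with probability $w$. Call the resulting network $\mathcal N(X)$.

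**Theorem 1.2 (Parabolicity).** *$X$ is parabolic if and only if the series in Theorem 1.1 diverge and the random walk on $\mathcal N(X)$ is recurrent.*

The proof compares the energies of $X$ and $\mathcal N(X)$ with universal constants. For bounded cuffs the theorem reduces to that of [BDS]; see Remark 4.3.

### 1.3. Tight flute surfaces

A *tight flute* is a chain of pairs of pants $P_0,P_1,\dots$. The first has two punctures and a cuff $\alpha_1$. For $n\ge1$, $P_n$ has one puncture and cuffs $\alpha_n,\alpha_{n+1}$. Let $\ell_n$ be the length of $\alpha_n$. As in [BHS], the twist on $\alpha_n$ is the signed distance between the feet of the perpendiculars from the two adjacent punctures, divided by $\ell_n$. We write $X(\{\ell_n,t\})$ when all twists equal $t\in\mathbb R/\mathbb Z$. The sequence $\ell_n$ is *concave* if $\Delta_n=\ell_{n+1}-\ell_n$ is nonnegative and nonincreasing.

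**Theorem 1.3 (Constant twist).** *Let $\ell_n\to\infty$ be concave, and let $X=X(\{\ell_n,t\})$.*

1. *If $t=p/q$ in lowest terms, then parabolicity of $X$ and completeness of $X$ are each equivalent to $\sum_n e^{-\ell_n/(2q)}=\infty$.*
2. *If $t$ is irrational and $\ell_n=O(\sqrt n)$, then $X$ is parabolic.*

The cases $q=1,2$ are Theorems 1.5 and 1.7 of [BHS].

**Example 1.4.** For $\ell_n=c\log(n+1)$, the flute is parabolic unless $t$ is rational with denominator less than $c/2$. For $c=5$ it is parabolic when $t=1/3$ and not when $t=1/2$. This answers [BHS, Question 1.9(2)] in the negative.

Just beyond the growth rate $\sqrt n$, irrational twists behave differently from one another. Let $p_k/q_k$ be the convergents of $t$. Recall that $t$ is a *Brjuno number* if $\sum_k(\log q_{k+1})/q_k<\infty$.

**Theorem 1.5 (The Brjuno condition).** *Let $0<b\le1$, let $\ell_n=\sqrt n\,(\log n)^b$ for all large $n$, and let $t$ be irrational. Then $X(\{\ell_n,t\})$ is complete. It is parabolic if and only if*
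$$\sum_{k\ge2}\left(\frac1{(\log q_k)^{2b}}+\frac{\log q_{k+1}}{q_k}\right)=\infty.\tag{1.2}$$
*In particular, for $1/2<b\le1$ the geodesic flow is ergodic if and only if $t$ is not a Brjuno number.*

So for $\ell_n=\sqrt n\log n$ the ergodic twists form a residual set of measure zero. By the theorem of Brjuno and Yoccoz [Yo], they are the irrational $t$ for which $e^{2\pi it}z+z^2$ is not linearizable at $0$. The golden mean gives an explicit complete flute that is not parabolic. For irrational twists and faster growth Theorem 1.2 still applies, but we do not reduce it to a series.

### 1.4. Tools: orthogeodesic leaves and absorption

The orbits of $T$ are the leaves of the orthogeodesic foliation. For spines and this foliation see [BE, Lu, CF]. Estimating moduli along perpendiculars to a cuff, in logarithmic coordinates, is the method of [BHS]. That paper crosses one cuff at a time, whereas we follow each leaf through as many cuffs as it needs to acquire definite length.

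Other discretizations that preserve type are due to Kanai [Ka] and to Lyons and Sullivan [LS]. The first needs bounded geometry, and the second has transition probabilities defined through harmonic measure. The idea of keeping one degree of freedom for each triangle, however long and thin, goes back to Buser's bound on the number of small eigenvalues [Bu, Chapter 8].

On a flute, $T$ is a slowly varying version of a contracted rotation, for which see [LN]. Near a rational $p/q$ the punctures line up in $q$ walls, and a current must pass through $q$ narrow channels between them. Spreading out from these channels costs a resistance of order $(\log q_{k+1})/q_k$.

### 1.5. Outline of the paper

Section 2 describes the geometry of spines. Sections 3 and 4 prove Theorems 1.1 and 1.2, and Sections 5 and 6 prove Theorems 1.3 and 1.5.

We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ when also $g\lesssim f$. In Sections 2–4 the constants are universal unless stated otherwise. The symbol $\|x\|$ denotes the distance from $x$ to $\mathbb Z$.

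## 2. Spines and networks

The cut locus of $\partial P$ in $P$ is a geodesic graph whose vertices have valence at least three. Add the punctures as vertices. Give each edge the length of its projection to either adjacent boundary arc; the two lengths agree by reflection in the edge.

The Euler characteristic and the three boundary lengths identify this graph with the spine of §1.2, and the reflection symmetry of $P$ locates the feet of the seams. Projection of $P$ onto the spine along the normals to $\partial P$ is $1$-Lipschitz.

Let $h(x)$ be the length of the normal from $x\in\partial P$ to the spine.

**Lemma 2.1.** $\ \frac12w\le\tanh h\le2w$.

*Proof.* In Fermi coordinates $(x,r)$, a geodesic that is a graph over $x$ satisfies $\tanh r=c_1e^x+c_2e^{-x}$. So $g=\tanh h$ solves $g''=g$ over an edge $[0,m]$.

At a puncture $g=1$. Any other vertex sees three disjoint half-planes, each under the angle $2\arccos g$, so $g\ge1/2$ there. By the maximum principle, $g$ lies between $g_0/2$ and $g_0$, where $g_0=(e^{-x}+e^{x-m})/(1+e^{-m})$. Finally $w\le g_0\le2w$. ∎

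Put $\varphi=\arcsin\tanh r$. The coordinates $(x,\varphi)$ are conformal, and $P$ cut along its spine becomes
$$0\le\varphi\le\varphi_0(x),\qquad\text{where}\quad w/2\le\varphi_0\le\pi w.\tag{2.1}$$

A *half-side* is an arc of $\Sigma$ from a corner to an adjacent point over the midpoint of an edge. On it $w=e^{-x}$, with $x=0$ at the corner. Integration by parts gives Hardy's inequality on each half-side:
$$\int w\,|g-g(0)|^2\le4\int w\,|g'|^2.\tag{2.2}$$

The map $T$ preserves $dx$, and $\sigma T\sigma=T^{-1}$. The substitution $x\mapsto\sigma T^jx$ therefore shows that (1.1) is symmetric. We have $\sum_jp_j\le1$. The same inequality along backward orbits gives
$$\int_\Sigma w\sum_{j\ge1}p_j\cdot(g\circ T^j)\le\int_\Sigma wg\qquad(g\ge0).\tag{2.3}$$
The network is connected, and the conductances (1.1) at any vertex sum to at most $8$. The energy of $F:V\to\mathbb R$ is
$$\mathcal E(F)=\sum_P\kappa_P|\delta_PF|^2+\frac12\int_\Sigma w(x)\sum_{j\ge1}p_j(x)\,\bigl|F(v(x))-F(v(T^jx))\bigr|^2dx,\tag{2.4}$$
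where $\delta_PF$ is the difference of the values at the two vertices of $P$.

Write $\mathcal D$ for the Dirichlet integral. We use two standard facts [AS], [LP, Chapter 2].

- A surface is parabolic if and only if, for some (equivalently, every) nonempty relatively compact open set, there are compactly supported functions equal to $1$ on it with arbitrarily small $\mathcal D$.
- A network is recurrent if and only if there are finitely supported $F:V\to[0,1]$, equal to $1$ at a given vertex, with arbitrarily small energy. It is transient if and only if it carries a unit flow to infinity of finite energy.

## 3. Completeness

**Lemma 3.1.** *There is a universal $\epsilon_0>0$ with the following property. Suppose a geodesic of length $\lambda\le\epsilon_0$ enters a pair of pants at $y_0\in\Sigma$ and makes $j\le\infty$ consecutive crossings of pairs of pants. Then for every $x$ within distance $1$ of $y_0$ in $\Sigma$, the points $T^kx$ with $k<j$ are defined, and $\sum_{k<j}w(T^kx)\lesssim\lambda$.*

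*Proof.* Let the $k$-th crossing start at $y_k\in\Sigma$ and have length $\lambda_k$. Away from the spine, distance to $\partial P$ is convex along geodesics. So the crossing meets the spine, at height at most $\lambda_k$. By Lemma 2.1 and the Lipschitz property of the projection,
$$w(y_k)\le2\lambda_ke^{\lambda_k}.$$
For small $\epsilon_0$, the point $y_k$ is thus at distance more than $3$ from the corners. The crossing stays over a single edge and ends within $\lambda_k$ of $\sigma y_k$.

Hence $T$ is an isometry on the $2$-neighborhood of $y_k$, and $|Ty_k-y_{k+1}|\le\lambda_k$. By induction $|T^kx-y_k|\le1+\lambda$, so $w(T^kx)\lesssim\lambda_k$. ∎

*Proof of Theorem 1.1.* By Lemma 2.1, $h\lesssim w$ wherever $w\le1/4$. So if $\sum w(T^kx)<\infty$, the normals along the orbit form a path of finite length. Since $w$ is bounded below on each $\partial P$, this path eventually leaves every pair of pants. Thus $X$ is incomplete.

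Conversely, an incomplete $X$ contains an inextendible geodesic ray of finite length. Each pair of pants is complete, so the ray makes infinitely many crossings. Lemma 3.1, applied to a short tail, gives an interval of points $x$ for which the series converges. ∎

## 4. Comparison of energies

### 4.1. From the surface to the network

**Proposition 4.1.** *For every smooth $f$ on $X$ there is $F:V\to\mathbb R$ with $\mathcal E(F)\lesssim\mathcal D(f)$. The values of $F$ at the vertices of $P$ are averages of $f$ over subsets of the compact set $\{\varphi\le w/2\}\subset P$.*

*Proof.* Let $D(x)$ be the integral of $f_x^2+f_\varphi^2$ with respect to $\varphi$ over the two normals at $x$ and $\sigma x$. Then $\int_{\partial P}D=2\mathcal D_P$, where $\mathcal D_P$ is the Dirichlet integral of $f$ over $P$. Let $a(x)$ be the mean of $f(x,\varphi)$ over $0\le\varphi\le w(x)/2$. By (2.1), the bound $|w'|\le1$ and Cauchy–Schwarz,
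$$w|a'|^2\lesssim D,\qquad |a-f|^2+|a-a\circ\sigma|^2+|f-f\circ T|^2\lesssim wD.\tag{4.1}$$
Suppose two corners $x,x'$ face each other across an edge of length $m$, meaning that they begin two half-sides exchanged by $\sigma$. Then (2.2) and (4.1) give
$$\min(1,m)\,|a(x)-a(x')|^2\lesssim\mathcal D_P.\tag{4.2}$$

In each $P$ choose one side of one edge. In a theta graph, take the side of a shortest edge that lies on the same cuff as a side of a longest one of the other edges. Otherwise take a side of the bar, possibly of length zero. Define $F$ at the vertices of $P$ to be the values of $a$ at the corresponding ends of this side. On this side $\int1/w=2/\kappa_P$, so Cauchy–Schwarz gives $\kappa_P|\delta_PF|^2\lesssim\mathcal D_P$.

Consider a half-side over an edge $e$. By our choice, its corner can be reached from the chosen corner at the same vertex by at most two steps across edges at least as long as $e$. So (2.2), (4.1) and (4.2) give
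$$\int_{\partial P}w\,|f-F\circ v|^2\lesssim\mathcal D_P.$$
By (2.3), it now suffices to bound the integral in (2.4) with $f$ in place of $F\circ v$.

Write $w_k=w\circ T^k$. By (4.1),
$$|f-f\circ T^j|^2\lesssim\Bigl(\sum_{0\le k<j}w_k\Bigr)\sum_{0\le k<j}D\circ T^k.$$
Change variables in each term so that $D$ is evaluated at $x$. With $S_{ij}=\sum_{i<k<j}w_k$, the coefficient of $D(x)$ is at most
$$\sum_{i\le0<j}w_iw_j\,e^{-S_{ij}}(1+S_{ij})\lesssim\sum_{i\le0<j}w_iw_j\,e^{-S_{ij}/2}.$$
The last sum is a product of two one-sided sums. Since $w_k\le1$, each is at most $e^{1/2}\int_0^\infty e^{-S/2}dS$. ∎

### 4.2. From the network to the surface

**Proposition 4.2.** *Let $X$ be complete, and let $F:V\to[0,1]$ have finite support. There is a locally Lipschitz $f:X\to[0,1]$ such that:*

1. *$\mathcal D(f)\lesssim\mathcal E(F)$;*
2. *for each $\epsilon>0$, we have $f\le\epsilon$ outside finitely many pairs of pants;*
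3. *if $v$ is a vertex of $P$, then $|f-F(v)|^2\le C_P\,\mathcal E(F)$ on $\{\varphi>w/4\}\subset P$, where $C_P$ depends only on $P$.*

*Proof.* Extend $F$ along each edge with derivative proportional to $1/w$, and lift it to a function $\tilde F$ on $\Sigma$. By the definition of $\kappa_P$ and by (2.2),
$$\int w\bigl(|\tilde F'|^2+|\tilde F-F\circ v|^2\bigr)\lesssim\mathcal E(F).\tag{4.3}$$

Solve the equation
$$U=w\tilde F+(1-w)\,U\circ T$$
by iteration, starting from $0$. The factor $1-w$ vanishes at the corners, which are the only discontinuities of $T$, so every iterate is continuous. Since $|w'|=w$, induction shows that every iterate has Lipschitz constant at most $1+\sup|\tilde F'|$. The iterates increase to a Lipschitz solution $U:\Sigma\to[0,1]$.

By Theorem 1.1, $\sum_jp_j=1$ almost everywhere, and $U\circ T=\sum_jp_j\cdot(\tilde F\circ T^j)$. Put $Z=\tilde F-U\circ T$, so that $U-U\circ T=wZ$. Jensen's inequality, (2.3) and (4.3) give
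$$\int wZ^2\lesssim\mathcal E(F).$$

Let $g=|Z|+|\tilde F'|$. Differentiating the equation for $U$ gives $|U'|\le wg+(1-w)|U'|\circ T$. Iterating this gives $|U'|\circ T\le\sum_jp_j\cdot(g\circ T^j)$. By Jensen's inequality and (2.3) again,
$$\int w\bigl(|U'|^2+|U'|^2\circ T\bigr)\lesssim\int wg^2\lesssim\mathcal E(F).$$

Set $f_0=(U+U\circ\iota)/2$ and $G=(U+U\circ\sigma)/2$. The function $f_0$ descends to the cuffs. The function $G$ tends to $F(v)$ at every corner over $v$, so it descends to a continuous function on the spines. Since $\iota=T\sigma$, we have $f_0-G=-\frac12(wZ)\circ\sigma$. Therefore
$$\int_\Sigma\Bigl(\frac{|f_0-G|^2}{w}+w|f_0'|^2+w|G'|^2\Bigr)\lesssim\mathcal E(F).\tag{4.4}$$
Define
$$f(x,\varphi)=G(x)+\bigl(f_0(x)-G(x)\bigr)\max\bigl(0,\,1-4\varphi/w(x)\bigr).$$
This function is continuous on $X$. By (2.1), its Dirichlet integral is at most a constant times the left side of (4.4). This proves (1), and the bound on $G'$ proves (3).

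For (2), suppose $U(x)>\epsilon$. Then the orbit of $x$ reaches a pair of pants meeting the support of $F$ while its sum of $w$ is still below $\log(1/\epsilon)$. At most $4\log(1/\epsilon)$ of these steps have $w>1/4$. Between such steps, the normals along the orbit form paths of bounded length.

In a complete surface, only finitely many pairs of pants lie within bounded distance of a finite set of cuffs. Applying this a bounded number of times confines $x$ to finitely many pairs of pants. ∎

*Proof of Theorem 1.2.* Fix a pair of pants $P$ and a vertex $v$ of its spine. If $X$ is parabolic, it is complete. Apply Proposition 4.1 to compactly supported functions of small Dirichlet integral that equal $1$ on $\{\varphi\le w/2\}\subset P$. This shows that the network is recurrent.

Conversely, let $X$ be complete and the network recurrent. Apply Proposition 4.2 to $F$ with $F(v)=1$ and $\mathcal E(F)$ small. Truncate $3f-1$ to the range $[0,1]$. The result equals $1$ on a fixed open set, vanishes outside finitely many pairs of pants, and has small Dirichlet integral. Punctures have zero capacity, so it can be cut off near them at arbitrarily small cost. ∎

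**Remark 4.3.** If the $\kappa_P$ are bounded below, we may identify the two vertices of each spine. Indeed, making $F$ constant on each spine multiplies (2.4) by at most a constant.

Suppose all cuffs have length at most $L$. Then this identification is allowed, and $w\ge e^{-L/2}$. The term $j=1$ of (2.4) is comparable to the energy of the dual graph weighted by cuff lengths. By Cauchy–Schwarz, the $j$-th term is at most $j^2(1-e^{-L/2})^{j-1}$ times that energy. This recovers [BDS, Theorem 1.1].

## 5. Flute surfaces with constant twist

Let $\ell_n\to\infty$ be concave. Constants may now depend on this sequence.

### 5.1. The network of a flute

For $n\ge1$, the spine of $P_n$ is a loop of length $\ell_n$ together with a bar of length $\Delta_n/2$ ending at the puncture. Parametrize $\alpha_n\subset\partial P_n$ by $u\in\mathbb R/\ell_n\mathbb Z$, with the corner at $0$, and write $|u|$ for the distance to $0$. Then $w=e^{-|u|}$, and $T$ is the injective map
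$$u_{n+1}=u_n+\Delta_n/2+t\ell_{n+1}\pmod{\ell_{n+1}},\qquad 0<u_n<\ell_n.\tag{5.1}$$

A *particle issued from $(i,y)$*, where $|y|\le\ell_{i+1}/2$, starts at $u_{i+1}=y+t\ell_{i+1}$ and follows (5.1). It is stopped at time $n$ with probability $e^{-|u_n|}$. Let $J$ be its stopping time, and put
$$c(i,j)=\int e^{-|y|}\,\mathbb P_{i,y}(J=j)\,dy\qquad(0\le i<j).$$

**Proposition 5.1.** *The flute is complete if and only if $\sum e^{-|u_n|}=\infty$ along every infinite orbit of (5.1). It is parabolic if and only if, in addition, the network $c(i,j)$ on $\{0,1,2,\dots\}$ is recurrent.*

*Proof.* An orbit of $T$ may first descend the flute. It then turns once, over a bar or in $P_0$, and afterwards follows (5.1). This gives the first assertion.

The bars have bounded length, so Remark 4.3 lets us use one vertex for each $P_n$. On $\alpha_{i+1}\subset\partial P_i$ we have $w\asymp e^{-|y|}$. Hence the orbit segments without a turn contribute to (2.4) an amount comparable to the energy of $c(i,j)$.

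At a turn, $w\gtrsim1$. Split a turning segment there, apply the triangle inequality, and in each of the two terms sum over the other end using $\sum p_j\le1$. This bounds the contribution of the turning segments by a constant times that of the others. ∎

From now on $\mathcal E$ denotes the energy of the network $c(i,j)$.

We compare (5.1) with a rotation. Write $t=t_0+\eta$, let $\theta_{n+1}=\theta_n+t_0$ in $\mathbb R/\mathbb Z$, and put $\psi(\theta)=\{\theta\}-\frac12$. Suppose $u_n=\ell_n\theta_n+e_n$ with $0<\ell_n\{\theta_n\}+e_n<\ell_n$. Then $u_{n+1}=\ell_{n+1}\theta_{n+1}+e_{n+1}$, where
$$e_{n+1}=e_n+\eta\,\ell_{n+1}-\Delta_n\psi(\theta_n).\tag{5.2}$$
Taking $e_n=\eta=0$ shows that every orbit satisfies
$$u_{n+1}/\ell_{n+1}=u_n/\ell_n+t+O(\Delta_n/\ell_n)\pmod1.\tag{5.3}$$

### 5.2. Rational twists

*Proof of Theorem 1.3(1).* Here constants may depend on $q$. Put $g_n=e^{-\ell_n/2q}$ and $g_0=1$. Call the points of $(\mathbb Z+\frac12)/q$ *centers*, and use (5.2) with $\eta=0$ and $\theta_n$ a center. The sequence $\psi(\theta_n)$ has period $q$ and mean zero. By summation by parts, every solution $e_n$ of (5.2) varies by at most $K=q\Delta_1$.

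Suppose $\sum g_n<\infty$. Start with $e_m=0$ at a time when $\ell_m/2q>K$. Then (5.2) applies forever, and $|u_n|\ge\ell_n/2q-K$. So $X$ is incomplete.

Suppose $\sum g_n=\infty$. For any orbit, let $z_n$ be the distance from $u_n$ to $\ell_n(\mathbb Z+\frac12)/q$. We claim that
$$z_m\le z_n+K\qquad(m\le n).$$
This is trivial if $z_n+K\ge\ell_m/2q$. Otherwise, solve (5.2) backwards from time $n$, starting at the nearest center. The solution describes a true orbit on $[m,n]$, which is ours by injectivity. This proves the claim.

By (5.3), some $k\in[n,n+q)$ has $|u_k|\le\ell_n/2q-z_n+O(1)$. Hence
$$\sum_{n\le k<n+q}e^{-|u_k|}\gtrsim g_ne^{z_n}.\tag{5.4}$$
In particular $X$ is complete.

A particle issued from $(i,y)$ has $z_{i+1}\ge\ell_{i+1}/2q-|y|$. By the claim, $e^{z_n}\gtrsim1/\lambda$ for all $n>i$, where $\lambda=\min(1,g_ie^{|y|})\ge g_i$. Put $H(n)=\sum_{k<n}g_k$. By (5.4), the variable $(H(J)-H(i))/\lambda$ has a uniformly exponential tail. Therefore
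$$\sum_{j>i}c(i,j)\,|H(j)-H(i)|^2\lesssim\int e^{-|y|}\lambda^2\,dy\lesssim g_i.$$
The finitely supported function $\max(0,1-H/L)$ thus has energy $O(1/L)$ as $L\to\infty$. So $X$ is parabolic. ∎

### 5.3. Irrational twists

Let $t$ be irrational, and put
$$N(L)=\#\{n:\ell_n\le L\},\qquad M_k=2\sum_{i<k}q_{i+1}/q_i.$$
The Denjoy–Koksma inequality [He] gives $|\sum_{n<q_i}\psi(\theta+nt)|\le2$ for every $\theta$. Splitting into such blocks shows that every sum of this kind with at most $q_k$ terms is bounded by $M_k$. Since $q_{k+2}\ge2q_k$,
$$\sum_kM_k/q_k\lesssim\sum_i1/q_i<\infty.\tag{5.5}$$

**Lemma 5.2.** *If $\ell_n\le q_k$ and $\Delta_nM_k\le K$, then the distance from $\alpha_n$ to $\alpha_{n+q_k}$ is at least $\epsilon(K)>0$.*

*Proof.* Apply (5.2) to an orbit starting on $\alpha_n$, with $\eta=0$ and $e_n=0$. For $n\le m<n+q_k$ we have $|e_m|\le K$ and $\ell_m\le(1+\Delta_1)q_k$. The corresponding points $\theta_m$ are $2/q_k$-dense.

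Take the first $m$ with $\ell_m\|\theta_m\|\le K+2(1+\Delta_1)$. Formula (5.2) is valid until then, so $|u_m|\le2K+2(1+\Delta_1)$. Thus every orbit through these pants has a definite sum of $w$. Now apply Lemma 3.1 to a shortest path between the two cuffs. ∎

**Proposition 5.3.** *If $\sum_kN(q_k)/q_k^2=\infty$, the flute is parabolic.*

*Proof.* By (5.5), we may discard those $k$ with $N(q_k)<q_kM_k$. Concavity gives $N(2L)\ge2N(L)-1$. So after passing to large $k$ in a suitable class modulo $4$, the windows $[N(q_k)/2,\,N(q_k)]$ do not overlap.

In such a window $\Delta_n\le\ell_n/(n-1)\lesssim q_k/N(q_k)$, so $\Delta_nM_k\lesssim1$. The window contains $\gtrsim N(q_k)/q_k$ disjoint runs of $q_k$ pants. Each run has area $2\pi q_k$, so by Lemma 5.2 the extremal distance between its two cuffs is $\gtrsim1/q_k$. The serial rule and the modular test [BHS, Proposition 7.3] finish the proof. ∎

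If $\ell_n=O(\sqrt n)$, then $N(q_k)\gtrsim q_k^2$ for large $k$. This proves Theorem 1.3(2).

## 6. The Brjuno condition

Completeness and type depend only on the end of the flute. So in Theorem 1.5 we may take $\ell_n=\ell(n)$, where $\ell$ is smooth, positive, increasing and concave on $[0,\infty)$, and equals $\sqrt x(\log x)^b$ for large $x$. For large $x$ and $L$,
$$\frac{\ell'}{\ell}\sim\frac1{2x},\qquad|\ell''|\lesssim\frac{\ell}{x^2},\qquad\ell'\asymp\frac{(\log\ell)^{2b}}{\ell},\qquad N(L)\asymp\frac{L^2}{(\log L)^{2b}}.\tag{6.1}$$

### 6.1. Channels

Fix a convergent $p/q=p_k/q_k$ with $q$ large. Put $Q=|qt-p|^{-1}$, so that $q_{k+1}\le Q\le2q_{k+1}$. Changing the sign of $t$ does not change the network, so assume $t=p/q+\eta$ with $\eta=1/(qQ)$. Constants are independent of $q$, and $o(1)$ refers to $q\to\infty$. Define
$$W=\frac{\ell}{2q},\qquad s=\frac{\ell}{Q},\qquad\gamma=s+\ell',\qquad\beta=\frac{Q\ell'}{2\ell},$$
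$$A(x)=-W(x)-\eta\int_0^x\ell,\qquad B(x)=W(x)-\eta\int_0^x\ell.$$
The functions $A$ and $B$ are the positions of the two walls of a channel, in a coordinate that stays constant along orbits. They satisfy
$$-A'=\frac sq(1+\beta)\asymp\frac\gamma q,\qquad-B'=\frac sq(1-\beta).\tag{6.2}$$
For $x\le Q/2$ we have $B\ge W/4$. For $x\ge Q/2$ we have $\beta\le2/3$ and $\gamma\asymp s$. The function $B$ has a single zero $n_0\sim3Q/4$.

In this subsection we consider only times when $W\ge2$ and $s=O(1)$. Write $u_m=\ell_m\theta_m+e_m$ with $\theta_m$ a center, and put $\theta_n=\theta_m+(n-m)p/q$. Call $Y=e_m-\eta\int_0^m\ell$ the *level* of the orbit, and set
$$d_n=\min\bigl(Y-A(n),\,B(n)-Y\bigr),\qquad\nu_n=q\|\theta_n\|-\tfrac12.$$

**Lemma 6.1.** *Suppose $d_n\ge1$ for $m\le n\le j$, and that either*

- *(a) $q\Delta_m=o(1)$, or*
- *(b) $\theta_m=\frac1{2q}+\frac pq$ and $q(\Delta_m-\Delta_j)=o(1)$.*

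*Then for $m\le n\le j$,*
$$u_n=\ell_n\theta_n+Y+\eta\int_0^n\ell+o(1+\nu_n),$$
*and in case (a) the error is $o(1)$. Moreover $|u_n|\ge d_n+\nu_n-o(1)$. Up to $o(1)$, $|u_n|$ equals $Y-A(n)$ if $\theta_n=\frac1{2q}$, and $B(n)-Y$ if $\theta_n=-\frac1{2q}$.*

*Proof.* The solution of (5.2) is
$$e_n=Y+\eta\int_0^n\ell-\sum_{m\le l<n}\Delta_l\psi(\theta_l)+o(1).$$
The sums $S_n=\sum_{m\le l<n}\psi(\theta_l)$ are periodic and $O(q)$. Summation by parts bounds the displayed sum by $\Delta_m|S_n|+O(q(\Delta_m-\Delta_n))$. This is $o(1)$ in case (a).

In case (b) we show that $S_n=O(1+\nu_n)$. For $0<r<q$, pairing $l$ with $r-l$ gives
$$2\sum_{0<l<r}\psi(lp/q)=(r-1)\{rp/q\}-\#\bigl\{0<l<r:\{lp/q\}<\{rp/q\}\bigr\}.$$
Both terms on the right lie in $[0,q\{rp/q\}]$. Replacing $p$ by $-p$ changes only the sign of the left side, so its absolute value is at most $q\|rp/q\|$. Shifting every argument by $1/2q$ changes the sum by $O(1)$. This gives the bound on $S_n$.

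Finally, let $\{\theta_n\}=(2l+1)/2q$, so that $\nu_n=\min(l,q-1-l)$. Up to the error just estimated,
$$\ell_n\{\theta_n\}+e_n=2lW(n)+Y-A(n),\qquad\ell_n-\ell_n\{\theta_n\}-e_n=2(q-1-l)W(n)+B(n)-Y.$$
Both are positive, so (5.2) applies at every step. The smaller of the two is $|u_n|$. ∎

**Lemma 6.2.** *Let $i<j$ and $q(\Delta_i-\Delta_j)=o(1)$. Suppose that for all $Y$ in an interval of length one, $d_n\ge1$ on $[i,j]$ and $\sum_{n=i}^je^{-d_n}\lesssim q$. Then, with congruences modulo $q$,*
$$c(i,j)\gtrsim e^{A(i)+A(j)-2Y}\ \text{ if }j\equiv i,\qquad c(i,j)\gtrsim e^{A(i)-B(j)}\ \text{ if }(j-i)p\equiv-1.$$

*Proof.* A particle issued from $(i,y)$ is in case (b), with $m=i+1$ and level $A(i)+y+o(1)$. During $q$ consecutive steps, $d_n$ varies by $O(1)$ and $\nu_n$ takes each value at most twice. So $\sum_{i<n<j}e^{-|u_n|}\lesssim1$, and each term is below $1/2$. The particle therefore reaches time $j$ with probability $\gtrsim1$. Multiply by $e^{-y}e^{-|u_j|}$ and integrate in $y$. ∎

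### 6.2. The spiral

Suppose $Q/q$ is large. Put $W_*=\min(Q/q,q)^{1/10}$, define $n_*$ by $W(n_*)=W_*$, and let $n_\flat=\max(n_*,Q/2)$. For $x\ge n_*$,
$$1/\gamma\lesssim\min(Q/q,\ell)\lesssim W^{11}.\tag{6.3}$$

Let $C_1$ be a large constant, and put $\rho=\log(C_1/s)$. Consider $x\ge n_\flat$ with $s(x)\le C_1$. By (6.3), $\rho\lesssim\log W$ there once $Q/q$ is large enough. Define $x^+>x$ by
$$B(x^+)=A(x)+2\rho(x).\tag{6.4}$$
This is the typical stopping time of a particle that escapes from the wall $A$ at time $x$.

**Lemma 6.3.** *We have $x^+-x\asymp Q$. Let $\xi$ be affine on $[n_\flat,n_\flat^+]$, with $\xi(n_\flat)=0$ and $\xi(x^+)=\xi(x)+1$ for all $x$. Then $\xi'\asymp1/Q$.*

*Proof.* Put $\epsilon=Q/x+(1+\rho)/W$, and note that $\beta\asymp Q/x$. Equation (6.4) says
$$\int_x^{x^+}s\,(1-\beta)=s(x)\,Q\,\bigl(1-\rho(x)/W(x)\bigr).$$
Hence $x^+-x\asymp Q$ and $x^+-x=Q(1+O(\epsilon))$. Differentiating (6.4) gives
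$$\frac{dx^+}{dx}=\frac{s(x)}{s(x^+)}\cdot\frac{1+\beta(x)+2\beta(x)/W(x)}{1-\beta(x^+)}.$$
By (6.1), the logarithms of the two factors are $-2\beta+O(\beta\epsilon)$ and $2\beta+O(\beta\epsilon)$.

Since $dx/x\asymp dW/W$, the sum of $\beta\epsilon$ along any orbit of $x\mapsto x^+$ is $\lesssim1+\int_1^\infty W^{-2}\log W\,dW$. So all iterates of this map are uniformly bi-Lipschitz. ∎

Define a curve in the flat cylinder $(\mathbb R/\mathbb Z)\times\mathbb R$ by
$$\zeta(x)=\Bigl(\xi(x),\ \int_{n_\flat}^x\frac{1}{QW}\Bigr).$$
It is a spiral with
$$|\zeta'|\asymp1/Q,\qquad|\zeta(x^+)-\zeta(x)|\asymp1/W(x).\tag{6.5}$$
An interval of length $q/s$ has an image of length $\asymp1/W$. The region between this image and the next turn of the spiral has area $\asymp W^{-2}$.

### 6.3. Transience

**Proposition 6.4.** *If the series (1.2) converges, the network $c(i,j)$ is transient.*

*Proof.* Keep only the convergents with $Q\ge2q$. At least one of any two consecutive convergents is kept [HW, Theorem 183]. So the next denominator $q'$ that is kept satisfies $Q/2\le q'\le2Q$.

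We choose large constants $K$, $C_1$ and $C_0$, in this order. Put $N_q=N(Kq)+1$, and call $[N_q,\,N_{q'}+2q']$ the *stage* of $q$. On it $W\ge K/2$ and $s\le3K$. The stages have bounded overlap. Let $\mathcal E_q$ be the energy of the edges within the stage of $q$.

A *block of size $m$* is a set $I$ of $mq$ consecutive integers, and $F_I$ denotes the mean of $F$ on it. Blocks $I,I'$ of sizes $m,m'$ are *linked* if $c(i,j)\gtrsim1/(mm')$ for all distinct $i\in I$, $j\in I'$ with $j-i$ in some fixed class modulo $q$. Averaging over the $qmm'$ pairs in that class gives
$$|F_I-F_{I'}|^2\lesssim\frac1q\sum_{i\in I,\ j\in I'}c(i,j)\,|F(i)-F(j)|^2.\tag{6.6}$$
Thus a link acts as a resistance $O(1/q)$. Each edge will be used in a bounded number of links.

Let $I$ and $I'$ be blocks of size one that start in $[N_q,N_q+q)$ and $[N_{q'},N_{q'}+q')$ respectively. We claim that
$$|F_I-F_{I'}|^2\lesssim\Omega_q\,\mathcal E_q(F),\qquad\Omega_q=\frac{N(q)}{q^2}+\frac{N(Q)}{Q^2}+\frac{\log Q}{q}+\Bigl(\frac{\log Q}{q}\Bigr)^2.\tag{6.7}$$

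*Step 1: the hypothesis of Lemma 6.2.* On the stage we have $i\ge q^{2-o(1)}$ and
$$q(\Delta_i-\Delta_j)\lesssim\frac{(\log\ell_i)^2}{W(i)}\min\Bigl(1,\frac{j-i}{i}\Bigr).$$
This is $o(1)$ if $j-i\lesssim q^{3/2}$. It is also $o(1)$ if $i\ge n_*$ and $j-i\lesssim Q$, because either $Q\le q^{3/2}$ or $W_*\ge q^{1/20}$. Every pair used below is of one of these two kinds.

*Step 2: the case $Q\le C_0q$.* Take $j=i+q$ and $Y-A(i)\in[1,2]$. On $[i,j]$ the function $B$ decreases by at most $s(j)\le W(j)$. So Lemma 6.2 gives $c(i,i+q)\gtrsim1$. A chain of $O(N(q)/q)$ linked blocks of size one then joins $I$ to $I'$, which proves (6.7). From now on assume $Q>C_0q$.

*Step 3: along a wall.* Let $j=i+lq$ with $l\lesssim\min(\lceil1/\gamma(i)\rceil,\,W(i)^{11})$. Take $Y-A(i)\in[1+\log l,\,2+\log l]$. On $[i,j]$ the functions $A$ and $B$ vary by $O(1+\gamma)$, so $d_n\ge1+\log l$ when $K$ and $C_0$ are large. Lemma 6.2 gives $c(i,j)\gtrsim l^{-2}$. Hence adjacent or overlapping blocks of comparable sizes in this range are linked.

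Starting from $I$, tile the stage up to $n_*$ by blocks of size $\asymp W^3$. This size is allowed, since $\gamma\lesssim W_*^{-5}$ there. The number of these blocks is
$$\lesssim\sum_{l\ge0}\frac{N(2^lKq)}{2^{3l}q}\lesssim\frac{N(q)}q.$$
Continue with $O(\log Q)$ blocks of doubling sizes, ending with a block $I_*\subset[n_*,2n_*]$ of size $\asymp1/\gamma(n_*)$. By (6.6), this chain contributes $O(N(q)/q^2+(\log Q)/q)$ to (6.7).

*Step 4: across a channel.* Tile the part of the stage beyond $n_\flat$ by blocks of size $\asymp\lceil1/s\rceil$, called *cells*. Consecutive cells are linked by Step 3.

The cells containing $x$ and $x^+$ are also linked. For $i$ and $j$ in them, (6.4) gives $B(j)-A(i)=2\rho+O(1)$, with an error independent of $C_1$. Take $Y-A(i)\in[\rho,\rho+1]$. By (6.2),
$$Y-A(n)\ge\rho+s(i)(n-i)/q,\qquad B(n)-Y\ge\rho-O(1)+s(i)(j-n)/3q.$$
For large $C_1$, Lemma 6.2 applies and gives $c(i,j)\gtrsim s^2$ when $(j-i)p\equiv-1$.

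If $n_*\ge Q/2$, then $I_*$ is linked to a cell by Step 3. Suppose $n_*<Q/2$, and put $\rho_*=\log(C_1/\gamma(n_*))$. There is a cell, at times $\asymp Q$, whose points $j$ satisfy
$$B(j)-A(i)=\rho_*+\rho(Q)+O(1)\qquad(i\in I_*).$$
Take $Y-A(i)\in[\rho_*,\rho_*+1]$, so that $Y<0$. For some constant $c>0$:

- $Y-A(n)$ is at least $\rho_*+c\gamma(n_*)(n-i)/q$ for $n\le2i$, and at least $W(n)/4$ afterwards.
- $B(n)-Y$ is at least $W(n)/4$ for $n\le Q/2$, and at least $\rho(Q)-O(1)+cs(Q)(j-n)/q$ afterwards.

In this case $Q\ge q^{3/2}$, so $W_*\ge q^{1/20}$ and $\sum_{n\ge n_*}e^{-W(n)/4}\lesssim1$. Lemma 6.2 gives $c(i,j)\gtrsim\gamma(n_*)s(Q)$ when $(j-i)p\equiv-1$. So $I_*$ is again linked to a cell. The block $I'$ is linked to a cell by Step 3.

*Step 5: the cylinder.* By (6.5), $\zeta$ maps the cells to a net in a flat cylinder of circumference $1$ and height
$$H\asymp qN(Q)/Q^2\asymp q/(\log Q)^{2b}.$$
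The local mesh is $\asymp1/W\gtrsim q/Q$. Cells whose images are within $O(1/W)$ of each other are joined by a bounded chain of links.

Interpolate the means of $F$ over the cells by a partition of unity at this mesh. By (6.6), the resulting function has Dirichlet integral $O(\mathcal E_q(F)/q)$. Near the image of each cell, it differs from the mean over that cell by $O((\mathcal E_q(F)/q)^{1/2})$.

Any two mesh squares can be joined by a chain of $O(\log Q+H+1/H)$ squares with bounded overlap, in which consecutive squares are adjacent and of comparable size. To build it, double the size until it is $\asymp\min(1,H)$, travel at that size, and shrink again. The Poincaré inequality along the chain bounds the squared difference of the means over any two cells by a constant times
$$\frac{\log Q+H+1/H}{q}\,\mathcal E_q(F).$$
Since $b\le1$, we have $1/(qH)\lesssim(\log Q)^2/q^2$. This proves (6.7).

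*Step 6: joining the stages.* Let $q^-$ be the kept denominator preceding $q$. Let $\mu_q(F)$ be the mean of $F(N_q+i+j)$ over $0\le i<q$ and $0\le j<q^-$. Then $\mu_q(F)$ is an average of the numbers $F_I$ in (6.7), and $\mu_{q'}(F)$ is an average of the numbers $F_{I'}$. So
$$|\mu_q(F)-\mu_{q'}(F)|^2\lesssim\Omega_q\,\mathcal E_q(F).$$
By (6.1) and the convergence of (1.2), $\sum\Omega_q<\infty$. For a fixed large $q$, Cauchy–Schwarz now gives $\mu_q(F)^2\lesssim\mathcal E(F)$ for all finitely supported $F$. In a recurrent network such functions can tend to $1$ pointwise with energy tending to $0$. So the network is transient. ∎

### 6.4. Recurrence

**Proposition 6.5.** *Suppose $q$ is large and $\log Q\ge q^{1/3}$. Put $R=Q^{1/100}$.*

1. *A particle alive at time $\lceil R\rceil$ stops before time $Q^{3/2}$ with probability $1-O(Q^{-10})$.*
2. *There is $F$ with values in $[0,1]$ such that $F=0$ on $[0,R]$, $F=1$ on $[Q^{3/2},\infty)$, and $\mathcal E(F)\lesssim q/\log Q$.*

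*Proof.* Put $\Lambda=(\log Q)^2$. Both $q$ and $\Lambda$ are $Q^{o(1)}$. We discard events of probability $O(Q^{-10})$, and also particles with $|y|>\Lambda$. Only particles issued before time $Q^{3/2}$ contribute to the energy, so this changes it by $O(Q^{-8})$.

*Step 1: the stopping rate.* For $R\le n\le Q^{3/2}$ we have $\gamma\le R^{-1/3}$ and $W\ge R^{1/3}$. Let $\delta_n$ be the distance from $u_n$ to $(\ell_n/q)\mathbb Z$. By (5.3),
$$|\delta_{n+1}-\delta_n|\lesssim R^{-1/3},\qquad\sum_{n\le l<n+q}e^{-|u_l|}\asymp e^{-\delta_n}.$$
We may therefore assume that $\delta_J\le\Lambda$, and that the particle stops within $q\Lambda$ steps of any time at which $\delta_n\le2$.

Consider a particle alive at a time $m\in[R,\,Q^{4/3}+1]$. Let $Y\in[A(m),B(m)]$ be its level with respect to the nearest center. Lemma 6.1(a) gives $\delta_n=d_n+o(1)$ until $\delta_n\le2$. Both sides change by $o(1)$ in $q\Lambda$ steps, so the equality holds for all $n\le J$. Thus the probability of stopping within $q$ steps of time $n$, given survival so far, is comparable to
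$$e^{A(n)-Y}+e^{Y-B(n)}.\tag{6.8}$$
Since $B(Q^{3/2}/2)<A(m)$, assertion (1) follows. Also,
$$A(J)\text{ or }B(J)\text{ is within }O(\Lambda)\text{ of }Y.\tag{6.9}$$
For a particle issued from $(i,y)$ with $i\ge R$, the level is $A(i)+|y|$ or $B(i)-|y|$, up to $o(1)$.

*Step 2: the test function.* Here $n_\flat=Q/2$. The zero $n_0$ of $B$ lies in $[n_\flat,n_\flat^+]$, at distance $\asymp Q$ from both ends. Put $\Gamma=|B'(n_0)|/\xi'(n_0)\asymp W(Q)$, and define
$$r(n)=B(n)\quad(n<Q/2),\qquad r(n)=\Gamma\,|\zeta(n)-\zeta(n_0)|\quad(Q/2\le n\le Q^{3/2}).$$
Let $F$ be $\log(r/R)/\log R$ truncated to $[0,1]$, and let $F=1$ beyond $Q^{3/2}$. For $n\le R$ we have $r<R$, so $F=0$. For $n\ge Q^{4/3}$ we have $r\gtrsim(n/Q)^{1/2}$, so $F=1$.

*Step 3: particles issued from $i<Q/2$.* For $i<R$ we may assume $J>R$, and we take the level at time $\lceil R\rceil$. We claim that
$$\min(r(n),R^3)=\min(|Y|,R^3)+O(\Lambda)\tag{6.10}$$
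for $n=J$, and also for $n=i$ when $i\ge R$.

First let $n<Q/2$. Then $|A(n)|\ge B(n)\ge W(n)/4$. If $B(n)\le2R^3$, then $n\le R^7$ and $|A(n)|=B(n)+o(1)$. So (6.10) follows from Step 1.

Now let $n=J\ge Q/2$, and note that $Y\ge A(Q/2)-1$. If $A(J)$ is the value near $Y$ in (6.9), then $J=Q/2+o(Q)$, and both $r(J)$ and $|Y|$ exceed $R^3$. If $B(J)$ is near $Y$, then $J\le n_\flat^++o(Q)$. On this range $r\asymp|B|$. Where $|B|\lesssim R^3$, Taylor's formula with $|B''|\lesssim W(Q)/Q^2$ gives $r=|B|+o(1)$. This proves (6.10).

If $i<R$, then $|Y|\le R^{2/3}$, so $F(J)=F(i)=0$. If $i\ge R$, then only those $i$ with $R/2\le r(i)\le2R^2$ contribute, and for them
$$|F(J)-F(i)|\lesssim|r(J)-r(i)|/W(i).$$
When $|y|\le\frac16\log R$, by (6.8) we may assume that the particle stops within $q\Lambda R^{1/6}$ steps. Then $r$ changes by at most $R^{-1/12}$. The remaining $y$ have total weight $O(R^{-1/6})$, and for them $r$ changes by $O(\Lambda)$. The total contribution is
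$$\lesssim\Lambda^2R^{-1/6}\sum_{i<Q}W(i)^{-2}\lesssim\Lambda^2R^{-1/6}q^2\log Q=o(1/\log Q).$$

*Step 4: particles issued from $Q/2\le i\le Q^{4/3}$.* Put $s=s(i)$ and $\lambda=se^{|y|}$. Rescale time by
$$\tau(n)=s(n-i)/q,\qquad\tau'(n)=s(n-i^+)/q,$$
and let $Z=\min\bigl(\tau(J),\,1+|\tau'(J)|\bigr)$. The stopping rate per unit of $\tau$ is comparable to (6.8) divided by $s$. By (6.2) and (6.4), it obeys the following bounds for some $c>0$.

- For $\tau\le1$, it is $\gtrsim1/\lambda$.
- If $Y=B(i)-|y|+o(1)$, it is $\gtrsim e^{c\tau}/\lambda$.
- If $Y=A(i)+|y|+o(1)$, then $B(n)-Y=2\rho(i)-|y|+B(n)-B(i^+)+o(1)$. So the rate is $\lesssim\lambda^{-1}e^{-c\tau}+\lambda e^{-c|\tau'|}$ for $\tau'\le0$, and $\gtrsim\lambda e^{c\tau'}$ for $\tau'\ge0$.

After decreasing $c$, these bounds give
$$\mathbb P(Z>z)\lesssim e^{-cz/\lambda}\quad(z\le1),\qquad\mathbb P(Z>z)\lesssim(\lambda+\lambda^{-1})e^{-cz}\quad(z\ge1).$$
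So we may assume $Z=O(\Lambda)$. They also give $\mathbb EZ^2\lesssim\lambda^2$ for $\lambda\le1$, and $\mathbb EZ^2\lesssim1+\log^2\lambda$ for $\lambda\ge1$. For each sign of $y$ we have $e^{-|y|}\,|dy|=s\,d\lambda/\lambda^2$. Hence
$$\int e^{-|y|}\,\mathbb EZ^2\,dy\lesssim s.$$

By (6.5), $|\zeta(J)-\zeta(i)|\lesssim Z/W(i)$. In particular $r$ changes by $O(\Lambda)$, so again only those $i$ with $R/2\le r(i)\le2R^2$ contribute. Each contributes
$$\lesssim\frac{s}{W(i)^2\,|\zeta(i)-\zeta(n_0)|^2\,\log^2R}.$$
Every $q/s$ consecutive values of $i$ account for an area $\asymp W^{-2}$ in the cylinder. So the total is
$$\lesssim\frac q{\log^2R}\int_{R/4\Gamma\,\le\,|\zeta|\,\le\,4R^2/\Gamma}\frac{d\mathrm{Area}}{|\zeta|^2}\lesssim\frac q{\log Q}.\qquad∎$$

*Proof of Theorem 1.5.* Call a convergent *exceptional* if $\log Q\ge q^{1/3}$.

We first prove completeness. If infinitely many convergents are exceptional, Proposition 6.5(1) shows that $\prod(1-e^{-|u_n|})=0$ along every infinite orbit, so $X$ is complete. Otherwise $q_i\ge(\log q_{i+1})^3$ for large $i$, and hence $M_k\lesssim q_k/(\log q_k)^3$. By (6.1), Lemma 5.2 applies at $n=N(q_k)$ for all large $k$, with a fixed $K$. So the cuffs $\alpha_n$ leave every bounded set, and $X$ is again complete.

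If (1.2) converges, then $X$ is not parabolic, by Propositions 5.1 and 6.4. If $\sum(\log q_k)^{-2b}$ diverges, then $X$ is parabolic, by (6.1) and Proposition 5.3.

It remains to treat a twist that is not a Brjuno number. Since $\sum q_k^{-2/3}<\infty$, the sum of $(\log Q)/q$ over the exceptional convergents diverges. Their windows $[R,Q^{3/2}]$ are eventually disjoint.

Suppose there is a unit flow of finite energy from $0$ to infinity. Let $E_q$ be its energy on the edges with an endpoint in the window of $q$, so that $\sum E_q<\infty$. By Proposition 6.5(1), the edges that jump over this window have total conductance $o(1)$. Pair the flow with the gradient of the function $F$ from Proposition 6.5(2). By Cauchy–Schwarz,
$$1\le\bigl(E_q\,\mathcal E(F)\bigr)^{1/2}+o(1).$$
Thus $E_q\gtrsim(\log Q)/q$, a contradiction. The network is recurrent, and $X$ is parabolic.

Finally, $q_k$ grows at least exponentially, so $\sum(\log q_k)^{-2b}$ converges whenever $b>1/2$. ∎
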